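\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sphere}[1]{\mathbb{S}^{#1}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}
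\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cone}{cone}
\newenvironment{summary}{\begin{quote}\small}{\end{quote}}

\title{Families of finite groups acting on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
D.~R.~Szab\'o asked which families of finite groups act faithfully on a single compact manifold. We answer this by an algebraic criterion: such a manifold exists if and only if the members $G$ of the family admit complexes of free $\Z G$-modules of bounded length whose homology is a non-zero free abelian group of bounded rank. The manifold can then be chosen to be a product of odd dimensional spheres, with every action free. We deduce a reduction of the question to Sylow subgroups. We also show that no compact manifold carries all the unitriangular groups $\UT_4(\F_p)$, which are metabelian of class $3$.
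\end{abstract}

\section{Introduction}\label{sec:intro}

The finite subgroups of the diffeomorphism group of a compact manifold $M$ are strongly restricted. Mann and Su bounded the rank of the elementary abelian ones \cite{MS63}. Ghys expected $\Diff(M)$ to be \emph{Jordan}, meaning that its finite subgroups have abelian subgroups of bounded index. Csik\'os, Pyber and E.~Szab\'o refuted this with Heisenberg groups acting on $\mathbb{T}^2\times\sphere{2}$ \cite{CPS14}, and Mundet i Riera gave many further examples \cite{Mun14}. D.~R.~Szab\'o then placed all special $p$-groups of order $p^r$, for all primes $p$, on one manifold, and posed the general problem.

\begin{question}[{\cite[Question~1.1]{Sza19}}]\label{q:main}
Describe the families of finite groups all of whose members embed into $\Diff(M)$ for one compact manifold $M$.
\end{question}

We call such a family \emph{realisable}. The members of a realisable family have bounded rank and contain nilpotent subgroups of bounded index \cite{CPS22}. In the other direction, the groups of bounded rank and nilpotency class at most $2$ form a realisable family \cite{Sza23}. See \cite{Mun23} for a survey. Our main result is a condition that is both necessary and sufficient. Put
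\[\Sigma_N:=(\sphere{1}\times\sphere{3}\times\dots\times\sphere{2N-1})^N.\]

\begin{thm}\label{thm:main}
For a family $\mathcal F$ of finite groups, the following are equivalent.
\begin{enumerate}
\item[(a)] $\mathcal F$ is realisable.
\item[(b)] There is $N$ such that every $G\in\mathcal F$ acts freely and smoothly on $\Sigma_N$.
\item[(c)] There is $N$ such that every $G\in\mathcal F$ admits a complex
\[0\to C_N\to\dots\to C_1\to C_0\to0\]
of finitely generated free $\Z G$-modules whose total homology is a non-zero free abelian group of rank at most $N$.
\end{enumerate}
\end{thm}

\begin{rem}
The manifolds $\Sigma_N$ are thus universal: for every compact manifold $M$ there is one $N$ such that all finite subgroups of $\Diff(M)$ act freely on $\Sigma_N$.

Condition (c) involves no topology. The complex need not be connected, and it need not carry a diagonal or satisfy duality. Neither of the two bounds can be dropped. Every group has the complex $\Z G$ of length $0$. The groups $\Z_p\rtimes\Z_p^\times$ have complexes with homology $\Z^2$ by \cite{Swa60}, but they have no nilpotent subgroups of bounded index.
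\end{rem}

Theorem~\ref{thm:main} is a homological answer to Question~\ref{q:main}; it does not list the groups. We give two applications. The first uses the fact that complexes can be glued one prime at a time.

\begin{cor}\label{cor:Sylow}
A family of finite groups is realisable if and only if its members contain nilpotent subgroups of bounded index and the family of all their Sylow subgroups is realisable.
\end{cor}

The second concerns the group $\UT_4(\F_p)$ of upper unitriangular $4\times4$ matrices.

\begin{thm}\label{thm:UT}
A compact manifold admits a faithful smooth action of $\UT_4(\F_p)$ for only finitely many primes $p$.
\end{thm}

\begin{rem}
These groups are metabelian of order $p^6$ and class $3$. So the theorems of \cite{Sza19} and \cite{Sza23} do not extend to class $3$, even for metabelian groups of order $p^6$.
\end{rem}

The model for Theorem~\ref{thm:main} is Swan's theorem, which turns a periodic resolution into a free action on a homotopy sphere \cite{Swa60}. Building free actions from spherical fibrations with prescribed Euler classes is the method of Adem and Smith \cite{AS01}. There the dimensions of the spheres are allowed to grow with the group, whereas we have to keep them fixed. From Benson and Carlson we take the use of the trace to split off the trivial module \cite{BC86} and the complexes attached to a system of parameters \cite{BC87}. The new ingredient is the parity argument of Proposition~\ref{prop:parity}. Through Lemma~\ref{lem:nilpotent}, the proof depends on the classification of finite simple groups.

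\paragraph*{Notations, conventions}
Manifolds and actions on them are smooth. A compact manifold may be disconnected and may have boundary. We write $\Z_m=\Z/m\Z$. A finite group has \emph{rank} at most $r$ if each of its subgroups is generated by $r$ elements. The \emph{fibre} of a map is its homotopy fibre. The total space of a spherical fibration over a finite CW complex is tacitly replaced by a homotopy equivalent finite complex of the expected dimension. A \emph{local system} on a connected space $X$ is a $\Z[\pi_1X]$-module. Given a map $X\to BG$, we regard $\Z G$-modules as local systems on $X$ and write $X_G$ for the associated $G$-cover. Cohomology with coefficients in a complex of local systems is denoted by $\HH^*$.

\section{Overview}\label{sec:overview}
\begin{summary}
We state the result behind Theorem~\ref{thm:main}, reduce the construction of actions to the vanishing of cohomology in a single degree (Lemma~\ref{lem:main}), and outline how this vanishing is achieved.
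\end{summary}

\begin{defn}
Let $V$ be an infinite, finitely generated graded abelian group. A \emph{model of type $(V,n)$} for a finite group $G$ is a chain complex $C$ of finitely generated projective $\Z G$-modules, concentrated in degrees $0,\dots,n$, with $H_*(C)\cong V$. It is \emph{homotopically trivial} if every $g\in G$ acts by a chain map that is homotopic to the identity over $\Z$.
\end{defn}

\begin{thm}\label{thm:model}
For every $(V,n)$ there is $N$ such that every finite group with a model of type $(V,n)$ acts freely and smoothly on $\Sigma_N$.
\end{thm}

The passage from homotopy theory to manifolds combines standard techniques: Wall's truncation \cite{Wal65}, Mather's mapping torus \cite{Mat65}, and thickening.

\begin{lem}\label{lem:main}
Let $\ell\geq3$ and let $Y$ be a product of spheres of positive dimensions with $\dim Y<\ell$. Let $X$ be a finite connected CW complex with an epimorphism of $\pi_1X$ onto a finite group $G$. Suppose that there is an $(\ell+1)$-connected map $Y\to X_G$, and that $H^{\ell+1}(X;M)=0$ for every local system $M$. Then $G$ acts freely and smoothly on $Y\times\sphere1\times\sphere{2\ell+5}$.
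\end{lem}
\begin{proof}
Let $K$ be the $\ell$-skeleton of $X$ and $D_*$ the cellular chain complex of the universal cover $\tilde X$. Since $H_\ell(\tilde X)=H_\ell(\tilde Y)=0$, the module $Z:=H_\ell(\tilde K)$ equals $\partial D_{\ell+1}$. The cocycle $\partial:D_{\ell+1}\to Z$ is a coboundary by assumption, so there is a retraction $\sigma:D_\ell\to Z$.

Every element of $Z$ is the Hurewicz image of an element of $\ker(\pi_\ell K\to\pi_\ell X)$. Alter the identity of $K$ on each $\ell$-cell $c$ by such an element with image $-\sigma(c)$. We get a map $f:K\to K$ which is the identity on the $(\ell-1)$-skeleton, annihilates $Z$, and is homotopic in $X$ to the inclusion relative to that skeleton.

The mapping torus $T_f$ therefore maps to $X\times\sphere1$, inducing an isomorphism on $\pi_1$. Its universal cover is the telescope of $\tilde f$, which has the homology of $\tilde X$ below degree $\ell$ and no homology from degree $\ell$ on. The $G$-cover of $T_f$ has dimension at most $\ell+1$, so its map to $X_G\times\sphere1$ lifts to $S:=Y\times\sphere1$. By Whitehead's theorem, the lift is a homotopy equivalence.

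Replace $T_f$ by a homotopy equivalent simplicial complex of the same dimension, embed it in $\R^{\dim S+2\ell+6}$, and let $W$ be the $G$-cover of a smooth regular neighbourhood. Then $W$ is a compact parallelisable manifold with a free $G$-action, and $\pi_1\partial W\cong\pi_1W$. By general position, a homotopy equivalence $S\to W$ is homotopic to an embedding into the interior. Its normal bundle is stably trivial of rank larger than $\dim S$, hence trivial. By excision and duality, the complement of an open tubular neighbourhood is an $h$-cobordism from $S\times\sphere{2\ell+5}$ to $\partial W$. Its fundamental group is free abelian, so its Whitehead group vanishes \cite{BHS64}. The $s$-cobordism theorem gives $\partial W\cong S\times\sphere{2\ell+5}$.
\end{proof}

We construct $X$ as a tower of spherical fibrations over a skeleton of $BG$. Let $C$ be a model. The complex $\End_\Z(C)$ consists of projective modules, so cohomology with coefficients in it vanishes in high degrees. A class in $\HH^0(X;\End_\Z(C))$ of non-zero trace would transfer this vanishing to all coefficients, up to a scalar. The identity is of no use, since its trace is the Euler characteristic. Instead we take the involution $\varepsilon$ acting as $(-1)^i$ on $H_i(C)$, whose trace is the rank of $V$. The obstructions to extending $\varepsilon$ over the base are of two kinds. Up to bounded torsion, those of odd degree vanish because $\varepsilon^2=1$. Those of even degree can be killed by odd dimensional spheres.

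This leaves a bounded set of primes untreated. That set depends on the dimension of the skeleton, so it has to be handled by further spheres whose dimension is chosen in advance. The group theory needed for this is in \S\ref{sec:groups}, and both towers are built in \S\ref{sec:fibrations}. The obstruction behind Theorem~\ref{thm:UT} is in \S\ref{sec:UT}, and \S\ref{sec:proofs} assembles the proofs.

\section{Groups admitting a model}\label{sec:groups}
\begin{summary}
Up to bounded index, a group with a model is nilpotent of bounded rank (Lemma~\ref{lem:nilpotent}). After a further passage to a subgroup, its cohomology has parameters in degree $2$ that lift modulo any prescribed integer (Lemma~\ref{lem:parameters}).
\end{summary}

Over $\Z$, a model $C$ is homotopy equivalent to a direct sum of free resolutions of the groups $V_i$. Hence the graded ring
\[R:=H^*(\E),\qquad\text{where }\E:=\End_\Z(C),\]
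depends only on $V$. We grade $\E$ cohomologically, so it lies in degrees $-n,\dots,n$. The group $G$ acts on $\E$ by conjugation, and each $\E^t$ is a projective $\Z G$-module. If $C$ is homotopically trivial, then $G$ acts trivially on $R$.

We use two group theoretic results from \cite[Lemma~3.1 and the Reduction Theorem]{CPS22}.
\begin{enumerate}
\item[(G1)] If all elementary abelian subgroups of a finite group have rank at most $a$, then the group has rank at most $a^2/2+2a+1$.
\item[(G2)] For all $r$ and $T$ there is $I$ such that a finite group of rank at most $r$ has either a nilpotent normal subgroup of index at most $I$, or a subgroup $P\rtimes Q$ of the following kind. The group $P$ is a special $p$-group of order at most $p^{2r}$, the group $Q$ is cyclic of prime power order prime to $p$, and the image of $Q$ in $\Aut(P)$ has order at least $T$.
\end{enumerate}
The next proof adapts counting arguments of \cite{MS63} and \cite{CPS22} to chain complexes.

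\begin{lem}\label{lem:nilpotent}
If $G$ has a model $C$ of type $(V,n)$, then $G$ has a nilpotent subgroup over which $C$ is homotopically trivial, and whose index and rank are bounded in terms of $(V,n)$.
\end{lem}
\begin{proof}
The action gives a homomorphism $G\to(R^0)^\times$. As $R^0$ is a finitely generated abelian group, the image has bounded order by Minkowski's theorem. Passing to the kernel, we may assume that $C$ is homotopically trivial.

Let $\Bbbk=\overline{\F}_p$, and let $c$ bound $\dim H^*(\Hom(C,\Bbbk))$ for all $p$. For $L\leq G$ and a character $\chi:L\to\Bbbk^\times$, there is a spectral sequence
\[H^s(L;\chi)\otimes H^t(\Hom(C,\Bbbk))\Rightarrow H^{s+t}(\Hom_L(C,\chi)).\]
The abutment vanishes above degree $n$, and no differential leaves the lowest non-zero row. Therefore
\begin{equation}\label{eq:count}
\dim H^s(L;\chi)\leq c\cdot\max_{s'<s}\dim H^{s'}(L;\chi)\qquad\text{for }s>n.
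\end{equation}
For $L=\Z_p^a$, trivial $\chi$ and $s=n+1$, this reads $(n+a)/(n+1)\leq c$. By (G1), the rank of $G$ is at most some $r=r(V,n)$.

It remains to bound the order of the image of $Q$ for a subgroup $P\rtimes Q$ as in (G2). For $p=2$ the order of $P$ is bounded, so let $p$ be odd. The subgroup $\Omega$ generated by the elements of order $p$ in $P$ has exponent $p$, since $P$ has class at most $2$. The actions of $Q$ on $P$, on $\Omega$ and on $H^1(\Omega;\Bbbk)$ have the same kernel \cite[Theorems~5.3.10 and 5.1.4]{Gor80}. So some eigenvector $x\in H^1(\Omega;\Bbbk)$ has a character $\psi$ whose order is that of the image of $Q$.

The class $x$ is non-zero on some subgroup of order $p$. Its image under the $\Bbbk$-linear Bockstein is thus a non-nilpotent eigenvector with character $\psi$, and every power of $\psi$ occurs in $H^*(\Omega;\Bbbk)$. By \eqref{eq:count} for $L=\Omega\rtimes Q$, each of them occurs in some degree $s\leq n$. A central series with factors $\Z_p$ gives $\dim H^s(\Omega;\Bbbk)\leq\binom{s+2r-1}{s}$. This bounds the order of $\psi$.
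\end{proof}

\begin{lem}\label{lem:parameters}
Let $G$ be a finite nilpotent group of rank at most $r$, and let $m\geq1$. There are a subgroup $G_1$, of index bounded in terms of $r$ and $m$, and classes $y_1,\dots,y_r\in H^2(G_1;\Z_{m^2})$ such that $H^*(G_1;\F_p)$ is a finite module over $\F_p[y_1,\dots,y_r]$ for every prime $p\mid m$.
\end{lem}
\begin{proof}
We may treat the Sylow subgroups for $p\mid m$ separately. By a theorem of Symonds \cite[Theorems~3.4 and 4.1]{Sym19}, a $p$-group $P$ of rank at most $r$ has a subgroup $P_0$, of index bounded in terms of $p$ and $r$, whose mod $p$ cohomology ring is that of an abelian $p$-group of rank at most $r$. This has two consequences.

First, $H^*(P_0;\F_p)$ is finite over $r$ classes of degree $2$, some of which may be zero. The same holds for their restrictions to any subgroup of $P_0$, by Evens' finiteness theorem \cite{Eve61}.

Second, $H^3(P_0;\F_p)$ lies in the ideal generated by $H^1(P_0;\F_p)$, so it restricts to zero on the Frattini subgroup of $P_0$. Thus every $p$-group of rank at most $r$ has a subgroup of bounded index on which all of $H^3(-;\F_p)$ restricts to zero.

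The obstruction to lifting a class of degree $2$ from $\Z_{p^i}$ to $\Z_{p^{i+1}}$ lies in $H^3(-;\F_p)$. Applying the second consequence a bounded number of times, we lift the $r$ classes as far as required.
\end{proof}

\section{Constructing towers of spherical fibrations}\label{sec:fibrations}
\begin{summary}
We first realise suitable cohomology classes as Euler classes (Lemma~\ref{lem:Euler}). One tower then makes the cohomology in a range of degrees have bounded exponent (Proposition~\ref{prop:parity}), and a second one makes it vanish (Proposition~\ref{prop:vanishing}).
\end{summary}

The first lemma is in the spirit of Sullivan's profinite completion \cite{Sul05}. Its point is that $k$ is not changed.

\begin{lem}\label{lem:Euler}
For all $k,D\geq1$ there is $q_0=q_0(k,D)$ with the following property. Let $q$ be a multiple of $q_0$, let $Y\to X$ be a map of connected CW complexes of dimension at most $D$, and let $e\in H^{2k}(X;\Z)$.
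\begin{enumerate}
\item[(i)] If $e|_Y=0$, then $qe$ is the Euler class of an oriented $\sphere{2k-1}$-fibration over $X$ that is trivial over $Y$.
\item[(ii)] Suppose that $\dim Y<2k$ and that $e\equiv y^k\pmod q$ for some $y\in H^2(X;\Z_q)$ with $y|_Y=0$. Then $e$ is the Euler class of such a fibration.
\end{enumerate}
\end{lem}
\begin{proof}
The classifying space $\mathfrak B$ of oriented $\sphere{2k-1}$-fibrations is simply connected with finitely generated homotopy groups, and the Euler class $\mathfrak B\to K(\Z,2k)$ is a rational equivalence. So this map has a Moore--Postnikov tower of principal fibrations whose fibres are Eilenberg--Mac\,Lane spaces of finite groups. Choose a stage $\mathfrak B'$ for which $\mathfrak B\to\mathfrak B'$ is $(D+1)$-connected. It classifies the fibrations over complexes of dimension at most $D$.

Let $P_q$ be the homotopy pullback of
\[K(\Z_q,2)\xrightarrow{\,y\mapsto y^k\,}K(\Z_q,2k)\longleftarrow K(\Z,2k).\]
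The fibre $F_q$ of $P_q\to K(\Z_q,2)$ is a $K(\Z,2k)$, and $F_q\to P_q\to K(\Z,2k)$ is multiplication by $q$. The fundamental class $\iota$ of $K:=K(\Z,2)$ gives a map $(\iota\bmod q,\iota^k):K\to P_q$. With simplicial cocycles as models, these maps commute with the reductions $P_{q'}\to P_q$ for $q\mid q'$.

We claim that $\varinjlim_qH^*(P_q,K;A)=0$ for every finite abelian group $A$. It suffices to take $A=\F_p$. The fibres of $P_q$ and of $K$ over $K(\Z_q,2)$ are both of the form $K(\Z,j)$, and the transition maps on them are multiplication by $q'/q$. Multiplication by $p$ induces zero on $\tilde H^*(K(\Z,j);\F_p)$, as this is generated by Steenrod operations on the fundamental class. In the direct limit, the two Serre spectral sequences therefore collapse to the cohomology of the common base. This proves the claim.

The map $\iota^k:K\to K(\Z,2k)$ lifts to $\mathfrak B$: take the sphere bundle of the sum of $k$ copies of the universal line bundle. We extend this lift over $P_q$, one stage of the tower at a time. Each obstruction lies in a group $H^*(P_q,K;A)$ with $A$ finite, so it vanishes once $q$ is replaced by a multiple. Hence $P_q\to K(\Z,2k)$ lifts to $\mathfrak B'$ for some $q=q_0$, and then for all its multiples.

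In case (i), pull back along $X\xrightarrow{e}F_q\to P_q$, which is null-homotopic on $Y$. In case (ii), pull back along a map $X\to P_q$ given by $(y,e)$. Its restriction to $Y$ lifts to $F_q$, so it is null-homotopic because $\dim Y<2k$.
\end{proof}

In the rest of this section, $B$ is the $h$-skeleton of a CW model of $BG$ with finite skeleta, where $h\geq3$. Its $G$-cover is $(h-1)$-connected. So if $X\to B$ has connected fibre $Y$, then $Y\to X_G$ is $(h-1)$-connected.

\begin{lem}\label{lem:range}
Let $X\to B$ be a map whose fibre is a connected complex of dimension $\delta$. Let $\Lambda$ be $\Z$ or $\F_p$, and let $\mathcal P$ be a cochain complex of finitely generated projective $\Lambda G$-modules in degrees $u,\dots,v$. Then for every local system $M$ of $\Lambda$-modules on $X$,
\[\HH^j(X;\mathcal P\otimes_\Lambda M)=0\qquad\text{for }\delta+v<j<h+u.\]
\end{lem}
\begin{proof}
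We have $H^i(X;\Lambda G\otimes_\Lambda M)=H^i(X_G;M)$. For $i<h$ this injects into the cohomology of the fibre, so it vanishes for $\delta<i<h$. Now filter $\mathcal P$ by degree.
\end{proof}

Fix $(V,n)$ and define
\begin{equation}\label{eq:Y}
Y:=\prod_{\substack{2\leq\rho\leq n+1\\ \rho\text{ even}}}(\sphere{\rho-1})^{\rk R^{1-\rho}},\qquad d_1:=\dim Y.
\end{equation}
Here $\rk$ is the torsion-free rank. Note that $Y$ does not depend on $h$. Let $\tr:\E\to\Z$ be the supertrace, which is a $G$-invariant chain map.

\begin{prop}\label{prop:parity}
There is $m_0\geq1$, depending only on $(V,n)$ and $h$, with the following property. For every group $G$ with a homotopically trivial model of type $(V,n)$, there are a finite complex $X$ of dimension at most $h+d_1$, a map $X\to B$ with fibre $Y$, and a class $U\in\HH^0(X;\E)$ with $\tr U=m_0$.
\end{prop}
\begin{proof}
For a connected space $X$ over $B$, filter the algebra of singular cochains with values in $\E$ by cochain degree. This gives a multiplicative spectral sequence
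\[E_2^{s,t}(X)=H^s(X;R^t)\Rightarrow\HH^{s+t}(X;\E),\]
natural in $X$, in which the coefficients $R^t$ are constant. If $X\to B$ is null-homotopic, then $\E$ is a constant complex on $X$. It is quasi-isomorphic to $R$ with zero differential, so the sequence degenerates at $E_2$.

Split $C$ up to $\Z$-homotopy into free resolutions of the $V_i$, and let $\varepsilon\in R^0$ act as $(-1)^i$ on the $i$th summand. Then $\varepsilon^2=1$ and $\tr\varepsilon=\rk V>0$. The ring $R\otimes\Q$ consists of the graded endomorphisms of $V\otimes\Q$, and those of even degree commute with $\varepsilon$. So if $\tau\geq1$ annihilates the torsion of $R$, then
\begin{equation}\label{eq:commute}
\tau(\varepsilon z-z\varepsilon)=0\qquad\text{for }z\in R^t,\ t\text{ even}.
\end{equation}
Let $q$ be a common multiple of the numbers $q_0(k,h+d_1)$ with $2k\leq n+1$.

For $\rho=2,\dots,n+2$ we construct a map $X_\rho\to B$ and an integer $\lambda_\rho\geq1$, independent of $G$, such that $\lambda_\rho\varepsilon$ survives to $E_\rho^{0,0}(X_\rho)$. The fibre $Y_\rho$ will be the product of the factors of \eqref{eq:Y} with index less than $\rho$. Start with $X_2=B$ and $\lambda_2=1$. Given $X_\rho$, put $u:=\lambda_\rho\varepsilon$ and $x:=d_\rho u$, and represent $x$ by $\tilde x\in H^\rho(X_\rho;R^{1-\rho})$.

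\emph{Suppose that $\rho$ is odd.} Applying $d_\rho$ to $u^2=\lambda_\rho^2\cdot1$ gives $ux+xu=0$. On the other hand $1-\rho$ is even, so \eqref{eq:commute} gives $\tau(u\tilde x-\tilde xu)=0$ in $E_2$, and hence $\tau(ux-xu)=0$ in $E_\rho$. Thus $2\tau ux=0$. Multiplying by $u$, we get $2\tau\lambda_\rho^2x=0$. So we may take $X_{\rho+1}:=X_\rho$ and $\lambda_{\rho+1}:=2\tau\lambda_\rho^3$.

\emph{Suppose that $\rho$ is even.} Write $R^{1-\rho}$ as the sum of $\Z^a$ and a finite group, and let $e_1,\dots,e_a\in H^\rho(X_\rho;\Z)$ be the components of $\tilde x$ in $\Z^a$. The spectral sequence of $Y_\rho$ degenerates, so $\tilde x|_{Y_\rho}=0$. By Lemma~\ref{lem:Euler}(i), there are $\sphere{\rho-1}$-fibrations over $X_\rho$ with Euler classes $qe_i$ that are trivial over $Y_\rho$. Let $X_{\rho+1}$ be their fibre product. Then $Y_{\rho+1}\simeq Y_\rho\times(\sphere{\rho-1})^a$. The class $\tau q\tilde x$ pulls back to zero on $X_{\rho+1}$, so we may take $\lambda_{\rho+1}:=\tau q\lambda_\rho$.

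Finally let $X:=X_{n+2}$. As $R^t=0$ for $t<-n$, the element $\lambda_{n+2}\varepsilon$ is a permanent cycle. It is therefore the restriction to a point of some $U\in\HH^0(X;\E)$, and $\tr U=\lambda_{n+2}\rk V=:m_0$.
\end{proof}

\begin{prop}\label{prop:vanishing}
For all $(V,n)$ and $r\geq1$ there are a product $Y'$ of odd dimensional spheres and integers $\ell$ and $J$ with the following property. Every nilpotent group $G$ of rank at most $r$ with a homotopically trivial model of type $(V,n)$ has a subgroup $G_1$ of index at most $J$ such that $\ell$, $Y'$, $G_1$ and some complex $X'$ satisfy the hypotheses of Lemma~\ref{lem:main}.
\end{prop}
\begin{proof}
We choose the constants in the following order. Take $k\geq2$ with $2k>d_1+n$, and put
\[Y':=Y\times(\sphere{2k-1})^r,\qquad d:=\dim Y',\qquad\ell:=d+n+1,\qquad h:=\ell+n+3.\]
Let $X\to B$, $U$ and $m_0$ be given by Proposition~\ref{prop:parity} for this $h$, and put $m:=m_0\,q_0(k,h+d_1)$. Let $G_1$ and $y_1,\dots,y_r$ be given by Lemma~\ref{lem:parameters} for this $m$. Denote by $X_1\to B_1$ the cover of $X\to B$ that belongs to $G_1$. Its fibre is still $Y$.

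Let $Z\to X_1$ be a map such that the fibre of $Z\to B_1$ is a connected complex of dimension $\delta$. For a local system $M$ on $Z$, the composite
\[H^j(Z;M)\xrightarrow{\,U\smile\,}\HH^j(Z;\E\otimes M)\xrightarrow{\,\tr\,}H^j(Z;M)\]
is multiplication by $m_0$. Applying Lemma~\ref{lem:range} for $G_1$ to the middle term, we get
\begin{equation}\label{eq:exponent}
m\cdot H^j(Z;M)=0\qquad\text{for }\delta+n<j<h-n.
\end{equation}

In particular $m\cdot H^{2k+1}(X_1;\Z)=0$. The integral Bockstein of $y_i^k\bmod m$ is $m$ times the integral Bockstein of $y_i^k\in H^{2k}(X_1;\Z_{m^2})$, so it vanishes. Hence there are classes $e_i\in H^{2k}(X_1;\Z)$ with $e_i\equiv y_i^k\pmod m$. The classes $y_i$ come from $B_1$, so they vanish on $Y$. By Lemma~\ref{lem:Euler}(ii), the $e_i$ are Euler classes of $\sphere{2k-1}$-fibrations that are trivial over $Y$. Let $X'$ be their fibre product over $X_1$. The fibre of $X'\to B_1$ is $Y'$, so $Y'\to X'_{G_1}$ is $(\ell+1)$-connected. Since $k\geq2$, the spaces $X'$ and $X_1$ have the same local systems.

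Let $p\mid m$ be a prime and $P$ the Sylow $p$-subgroup of $G_1$, which is a direct factor. In the derived category of $\F_pP$-modules, form
\[\mathcal K:=\bigotimes_{i=1}^r\cone\big(y_i^k:\F_p[-2k]\to\F_p\big).\]
The ring $H^*(P;\F_p)$ is finite over the classes $y_i^k$, so $H^*(P;\mathcal K)$ is finite dimensional (cf.\ \cite{BC87}). The only simple $\F_pP$-module is the trivial one, so the minimal injective resolution of $\mathcal K$ is bounded. As $\F_pP$ is self-injective, $\mathcal K$ is represented by finitely generated projective modules in the range of degrees of its cohomology, which is $0,\dots,r(2k-1)$. These modules remain projective when inflated to $G_1$.

The Gysin triangle identifies the derived direct image of $\F_p$ along an oriented spherical fibration with the cone of its Euler class. So the derived direct image along $X'\to X_1$ is the pullback of $\mathcal K$. For every local system $M$ of $\F_p$-vector spaces, Lemma~\ref{lem:range} now gives
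\begin{equation}\label{eq:modp}
H^j(X';M)=\HH^j(X_1;\mathcal K\otimes M)=0\qquad\text{for }d<j<h.
\end{equation}

Finally let $M$ be any local system on $X'$. For each prime $p\mid m$, we have $H^{\ell+1}(X';M/pM)=0$ and $H^{\ell+2}(X';\ker(p:M\to M))=0$ by \eqref{eq:modp}. So multiplication by $p$ is surjective on $H^{\ell+1}(X';M)$. Hence so is multiplication by $m$, which is zero by \eqref{eq:exponent} for $Z=X'$. Thus $H^{\ell+1}(X';M)=0$.
\end{proof}

\section{An obstruction for unitriangular groups}\label{sec:UT}
\begin{summary}
We show that the groups $\UT_4(\F_p)$ violate condition (c). A complex as in (c) is converted into a matrix of polynomials, and the action of two commuting elements forces this matrix to vanish on the centre.
\end{summary}

\begin{prop}\label{prop:UT}
Given $N$, if $p$ is large enough, then $G=\UT_4(\F_p)$ has no complex $C$ as in Theorem~\ref{thm:main}(c).
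\end{prop}
\begin{proof}
Suppose that $C$ exists. Throughout, bounded means bounded in terms of $N$. Denote the elementary matrices by $e_{ij}$, and put
\[K:=[G,G]=\langle e_{13},e_{24},e_{14}\rangle\cong\Z_p^3,\qquad t_1:=e_{12},\qquad t_2:=e_{34},\qquad T:=\langle t_1,t_2\rangle\cong\Z_p^2.\]
The quotient $S$ of $H^*(K;\F_p)$ by its nilradical is the symmetric algebra on the dual of $K$, with generators in degree $2$. We can write $S=\F_p[y_1,y_2,y]$, where $T$ fixes $y_1$ and $y_2$, and $t_iy=y+y_i$. Let $I:=(y_1,y_2)$.

Put $W:=\Hom(C,\F_p)$. For $p>N+1$ the group $\GL_N(\Z)$ has no element of order $p$, so $G$ acts trivially on $H_*(C)$ and on $H^*(W)$. Since $H_*(C)$ is torsion free, the $k$-invariants of $W$ between consecutive degrees are reductions of those of $\Hom(C,\Z)$. The latter are matrices over $H^2(G;\Z)=\Hom(G,\Q/\Z)$. Hence these $k$-invariants vanish on $K$.

\emph{Step 1: twisted complexes.} A \emph{twisted complex} over a differential graded algebra is a free right module on finitely many \emph{cells} $v_1,\dots,v_s$, of non-negative and non-decreasing degrees, with a differential $dv_j=\sum_iv_iA_{ij}$ such that $A_{ij}=0$ unless $|v_i|<|v_j|$. The non-zero entries of $A$ thus have degree at least $2$.

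Let $\A:=C^*(K;\F_p)$ and $\B:=C^*(T;\A)$ be the algebras of group cochains, and let $\B\to\A$ be the projection to $T$-degree $0$. The Postnikov filtration of $W$ has trivial modules as its factors. So the $\B$-module $C^*(T;C^*(K;W))$ is quasi-isomorphic to a twisted complex $L$ whose cells form a basis of $H^*(W)$. The entries of degree $2$ represent the $k$-invariants between consecutive degrees. By the five lemma, $L\otimes_\B\A$ computes $\HH^*(K;W)$. This vanishes above degree $N$, because $C$ is free.

\emph{Step 2: passage to polynomials.} We use a weight argument of a kind familiar from formality theorems, cf.\ \cite{CH22}. The group $\F_p^\times$ acts on $K$ by scalars, commuting with $T$. Let $\A^{(w)}$ be the eigenspace of $\A$ for the $w$th power of the character by which it acts on $H^1(K;\F_p)$. Using canonical truncations, define
\[\A':=\bigoplus_{w\geq0}\tau_{\leq2w}\A^{(w)},\qquad\B':=C^*(T;\A').\]
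These are differential graded algebras with an extra grading by the \emph{weight} $w$. Summation gives a $T$-equivariant morphism $\A'\to\A$. A second one, $\A'\to S$, takes the component of degree $2w$ of an element of weight $w$ to its class in $S$. They induce morphisms $\B'\to\B$ and $\B'\to C^*(T;S)$.

The generators of $H^*(K;\F_p)$ have degree $1$ or $2$ and weight $1$, so the weights of $H^j(K;\F_p)$ lie between $j/2$ and $j$. Consequently, if $c<w<p-1$, then the maps $\A'_{\leq w}\to\A$ and $\B'_{\leq w}\to\B$ have cones that are acyclic in degrees at most $c$. Here the subscript bounds the weight. Now let $L'$ be a twisted complex over $\B'$ with $s$ cells and with entries of weight at most $w_0$. Then
\begin{equation}\label{eq:weights}
\bigoplus_{i=1}^sv_i\,\B'_{\leq w+(s-i)w_0}\longrightarrow L'\otimes_{\B'}\B
\end{equation}
is a chain map whose source is a subcomplex of $L'$. Filtering by cells shows that it is an isomorphism on cohomology in degrees at most $c$, provided that $c<w$ and $w+sw_0<p-1$. The same holds with $\A'$ and $\A$ in place of $\B'$ and $\B$. We take $c=3N+2$.

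The cells of $L$ of a given degree are attached along cohomology classes of the twisted complex formed by the cells of lower degree. For large $p$, these classes can be lifted successively through \eqref{eq:weights}. So we may assume that $L=L'\otimes_{\B'}\B$, where the entries of $L'$ have bounded weight.

Write the image of the matrix of $L'$ in $C^*(T;S)$ as $D+\varrho+\sigma+\cdots$, where the terms have $T$-degree $0,1,2,\dots$ respectively. Denote the parts of polynomial degree $e$ by $D_e$ and $\varrho_e$. Only degrees $e\leq N$ occur. We have $D_0=0$ and $\varrho_0=0$, since all entries have degree at least $2$. We also have $D_1=0$, since the entries of degree $2$ vanish in $H^2(K;\F_p)$. Up to the signs of the individual terms, the equation $d^2=0$ gives
\begin{equation}\label{eq:MC}
\delta D=D\varrho+\varrho D,\qquad\delta\varrho=\varrho\varrho+D\sigma+\sigma D,
\end{equation}
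where $\delta$ is the coboundary for $T$ and the products are cup products.

\emph{Step 3: $D$ has entries in $I^2$ and $\varrho$ has values in $I$.} We prove this for $D_e$ and then for $\varrho_e$, by induction on $e$. Note that $(t_i-1)I^j\subseteq I^{j+1}$.

Let $e\geq2$ and let $f$ be an entry of $D_e$. In the first equation of \eqref{eq:MC}, only terms of smaller polynomial degree contribute to the right-hand side in degree $e$. So $(t_1-1)f\in I^3$. Write
\[f\equiv ay^e+(b_1y_1+b_2y_2)y^{e-1}\pmod{I^2}.\]
Computing $(t_1-1)f$ modulo $I^2$ gives $ea=0$. Computing it modulo $I^3$ then gives $(e-1)b_1=(e-1)b_2=0$. As $p>e$, we get $f\in I^2$.

Let $e\geq1$ and let $g$ be an entry of $\varrho_e$. By the second equation and what is already proved, $g$ is a crossed homomorphism $T\to S/I^2$. Write $g(t_i)\equiv c_iy^e\pmod I$. As $t_1$ and $t_2$ commute, we have $(t_1-1)g(t_2)\equiv(t_2-1)g(t_1)\pmod{I^2}$, that is,
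\[e(c_2y_1-c_1y_2)y^{e-1}\in I^2.\]
Thus $c_1=c_2=0$. Modulo $I$ the map $g$ is a homomorphism, so it vanishes.

\emph{Step 4: the contradiction.} Choose a cocycle $z\in\A'$ of weight $N+1$ and degree $2N+2$ that maps to $y^{N+1}$. Then $v_1z$ is a cocycle of $L'\otimes_{\B'}\A'$ whose degree lies between $N+1$ and $c$. By Step~1 it bounds in $L\otimes_\B\A$. By \eqref{eq:weights} for $\A'$, it already bounds in $L'\otimes_{\B'}\A'$. Mapping to $S$, we find that $v_1y^{N+1}$ lies in the image of $D$. This is impossible, as the entries of $D$ lie in $I$.
\end{proof}

\section{Proof of theorems}\label{sec:proofs}
\begin{summary}
We pass from a subgroup of bounded index to the whole group, which proves Theorem~\ref{thm:model}, and deduce the statements of \S\ref{sec:intro}.
\end{summary}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Combine Lemma~\ref{lem:nilpotent}, Proposition~\ref{prop:vanishing} and Lemma~\ref{lem:main}. They give a product $Z$ of odd dimensional spheres, depending only on $(V,n)$, such that every $G$ with a model of type $(V,n)$ has a subgroup $H$ of bounded index acting freely and smoothly on $Z$. Replacing $H$ by its normal core, we may assume that it is normal.

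We finish by coinduction, as in \cite{Oli79}. The group $G$ acts smoothly on the space $\Map_H(G,Z)\cong Z^{[G:H]}$ of $H$-equivariant maps. Evaluation at $1$ is $H$-equivariant, so $H$ acts freely on this space. For the same reason, $Q:=G/H$ acts freely on the torus $\prod_A\Map_A(Q,\sphere1)$, where $A$ runs over the cyclic subgroups of $Q$, each acting freely on $\sphere1$. Hence $G$ acts freely on the product of these two spaces. This is a product of a bounded number of odd dimensional spheres of bounded dimension, so it is a factor of a fixed $\Sigma_N$. Let $G$ act trivially on the remaining factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (b) implies (a). It also implies (c): take the chains of $\Sigma_N$ for a triangulation lifted from the quotient, and enlarge $N$. Under (c), the members of $\mathcal F$ have models of finitely many types. Since $\Sigma_N$ is a factor of $\Sigma_{N+1}$, Theorem~\ref{thm:model} gives (b).

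Assume (a), and let $G$ act faithfully on a compact manifold $M$ with $c$ components. Choose an invariant Riemannian metric. Let $P$ be the space of ordered $c$-tuples of orthonormal frames at points of distinct components. An isometry of a connected manifold that fixes a frame is the identity, so $G$ acts freely on $P$. The space $P$ is a compact manifold, possibly with corners, whose dimension and homotopy type depend only on $M$. A triangulation of $P/G$ yields a model of type $(H_*(P),\dim P)$ for $G$. Theorem~\ref{thm:model} again gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Sylow}]
The conditions are necessary by Theorem~\ref{thm:main} and Lemma~\ref{lem:nilpotent}.

Conversely, assume that they hold. By Theorem~\ref{thm:main}, all the Sylow subgroups act freely on one manifold $\Sigma_N$. Put $V:=H_*(\Sigma_N)$ and $n:=\dim\Sigma_N$. By Minkowski's theorem, every member of the family has a nilpotent subgroup $G=\prod_pG_p$ of bounded index such that each $G_p$ acts freely on $\Sigma_N$ and trivially on $V$. Inducing a model from a subgroup of bounded index gives a model of one of finitely many types. So by Theorem~\ref{thm:model}, it is enough to find a model of type $(V,n)$ for $G$.

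For each prime $p$ dividing $|G|$, let $C^p$ be the chain complex of the $G_p$-action with coefficients in $\Z_{(p)}$. Via $G\to G_p$, it is a complex of projective $\Z_{(p)}G$-modules. As $\Q G$ is semisimple, there is a morphism $C^p\to V\otimes\Q$ in the derived category of $\Z G$ that induces the inclusion on homology. Let $C$ be the homotopy fibre product over $V\otimes\Q$ of all the $C^p$ and of $V\otimes\Z[1/|G|]$.

Then $H_*(C)\cong V$. The localisation of $C$ at a prime $p$ is $C^p$ if $p$ divides $|G|$, and is $V\otimes\Z_{(p)}$ otherwise. In both cases it is a complex of projective $\Z_{(p)}G$-modules in degrees $0,\dots,n$. Resolve $C$ by finitely generated free modules in non-negative degrees, and truncate canonically in degree $n$. The top term is projective at every prime, hence projective. This is the required model.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UT}]
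An infinite family of the groups $\UT_4(\F_p)$ violates condition (c) by Proposition~\ref{prop:UT}. By Theorem~\ref{thm:main}, it is not realisable.
\end{proof}

\end{document}
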